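\documentclass[12pt]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\calX}{\mathcal{X}}
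\newcommand{\calY}{\mathcal{Y}}
\newcommand{\bs}{\backslash}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\GU}{\operatorname{GU}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\cind}{\operatorname{c-Ind}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\red}{\mathrm{red}}

\begin{document}

\title[Formal modular forms along the supersingular locus]{Formal modular forms along the supersingular locus and a Jacquet--Langlands correspondence in every weight}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By theorems of Serre and Ghitza, the systems of Hecke eigenvalues of Siegel modular forms modulo $p$, taken over all weights, are those of algebraic modular forms on a definite quaternionic unitary group $I$. We show that in genus at least $2$, and for odd $p$, the group $I$ also determines each individual space of Siegel modular forms as a Hecke module. For every weight, cohomological or not, this space is the space of homomorphisms into algebraic modular forms from one finitely presented smooth representation of $I(\Q_p)$, which does not depend on the level. The main step is to prove that every formal modular form along the supersingular locus is classical. We prove this modulo $p^r$, integrally, and on the rigid analytic tube, for a large class of Shimura varieties of PEL type.
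\end{abstract}

\maketitle

\section{Introduction}

Let $p$ be an odd prime, let $k=\bar\F_p$, and let $K\subset \GSp_{2g}(\A_f^p)$ be a neat compact open subgroup. Denote by $X_K$ the Siegel modular variety of genus $g$ and level $K$ over $k$. An algebraic representation $\rho$ of $\GL_g$, applied to the Hodge bundle, gives a vector bundle $V_\rho$ on $X_K$. For $g\geq 2$, the space of Siegel modular forms modulo $p$ of weight $\rho$ is
\[
M_\rho(K)=H^0(X_K,V_\rho).
\]
On the other hand, let $D$ be the quaternion algebra over $\Q$ ramified at $p$ and $\infty$. Let $I=\GU_g(D)$ be the similitude group of the definite hermitian form of rank $g$, and put $J=I(\Q_p)$. The space of algebraic modular forms
\begin{align}
\label{eq:alg}
\calA(K)=C^\infty\big(I(\Q)\bs I(\A_f)/K,\,k\big)
\end{align}
is a smooth representation of $J$. The Hecke operators away from $p$ act on both spaces.

For $g=1$, Serre \cite{Se} discovered that modular forms modulo $p$ and algebraic modular forms give the same systems of Hecke eigenvalues. This was proved for all $g$ by Ghitza \cite{Gh}, and extended to other Shimura varieties by Reduzzi \cite{Re} and by Terakado and Yu \cite{TY}. See also \cite{GK}. These theorems are obtained by restricting modular forms to the finite set of superspecial points, at the price of changing the weight. They compare the \emph{sets} of eigenvalues that occur when all weights are taken together. In higher genus they do not tell us how to read off from $\calA(K)$ in which weights a given system occurs, or with what multiplicity.

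In this paper we show that the Hecke module $M_\rho(K)$ itself can be recovered from $\calA(K)$ by finitely many conditions at $p$. Our main result is the following (see Theorem~\ref{thm:JL}).

\begin{theorem}
\label{thm:intro1}
Let $g\geq 2$. For every weight $\rho$ there is a finitely presented smooth representation $\Pi_\rho$ of $J$ over $k$ such that, for every neat level $K$, there is a Hecke equivariant isomorphism
\[
M_\rho(K)\cong \Hom_J\big(\Pi_\rho,\calA(K)\big).
\]
\end{theorem}

There is no regularity assumption on $\rho$. For instance, the theorem covers scalar weight $2$ in genus $2$, which does not correspond to any weight of $I$ in characteristic zero.

\begin{corollary}
\label{cor:intro}
For every maximal ideal $\mathfrak m$ of the unramified Hecke algebra we have
\[
M_\rho(K)[\mathfrak m]\cong \Hom_J(\Pi_\rho,\calA(K)[\mathfrak m]).
\]
In particular, the weights in which $\mathfrak m$ occurs, and its multiplicities, depend only on the isomorphism class of the $J$-representation $\calA(K)[\mathfrak m]$.
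\end{corollary}

To explain the proof, let $W=W(k)$, let $\calX_K$ be the Siegel modular variety over $W$, and let $\hat\calX_K$ be its completion along the supersingular locus of $X_K$. We call a section of $V_\rho$ on $\hat \calX_K$ a \emph{formal modular form}. By the uniformization theorem of Rapoport and Zink \cite{RZ},
\[
\hat\calX_K\cong\coprod_i\Gamma_i\bs\calM,
\]
where $\calM$ is a moduli space of $p$-divisible groups and the $\Gamma_i$ are discrete subgroups of $J$. Hence a formal modular form is a collection of $\Gamma_i$-invariant sections on $\calM$.

For Shimura curves at a prime dividing the discriminant, the uniformization of Cherednik and Drinfeld \cite{Dr} covers the whole special fiber. There formal forms are classical by formal GAGA, and this leads to the description of modular forms in terms of the Bruhat--Tits tree, see \cite{Te}. In our situation the supersingular locus only has dimension $\lfloor g^2/4\rfloor$, while $X_K$ has dimension $g(g+1)/2$. Nevertheless we prove the following (see Theorem~\ref{thm:formal}).

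\begin{theorem}
\label{thm:intro2}
Let $g\geq 2$, and let $R=W$ or $R=W/p^r$. For every vector bundle $V$ on $\calX_{K,R}$, the restriction map
\[
H^0(\calX_{K,R},V)\to H^0(\hat\calX_{K,R},V)
\]
is an isomorphism. Moreover, every formal rational function on the completion of $X_K$ along the supersingular locus is a rational function on $X_K$.
\end{theorem}

There is a version in characteristic zero, which allows level at $p$ and requires no growth condition (see Theorem~\ref{thm:rigid}).

\begin{theorem}
\label{thm:intro3}
Let $g\geq 2$, and let $\Sh$ be the Siegel modular variety over $\C_p$ of level $K_pK$, with $K_p\subset\GSp_{2g}(\Z_p)$ open. Let $\calS\subset\Sh^{\mathrm{an}}$ be the locus of supersingular reduction. Then every analytic section on $\calS$ of an algebraic vector bundle extends uniquely to an algebraic section on $\Sh$, and every meromorphic function on $\calS$ is rational.
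\end{theorem}

We prove all three theorems for Shimura varieties of PEL type A or C under a hypothesis on $J$, stated in Definition~\ref{def:H}. It holds, for example, for Picard modular surfaces and Hilbert modular surfaces at inert primes. Some hypothesis is needed, since Theorem~\ref{thm:intro2} fails when the supersingular locus is finite, as for $g=1$. We do not prove that ours is necessary in all cases. We also do not determine the structure of $\Pi_\rho$ beyond the presentation in Section~\ref{sect:4.3}.

The geometric input is the closure of the one-dimensional Ekedahl--Oort stratum, a supersingular curve whose importance was recognized by Oort \cite{Oo}. The generalized Hasse invariants of Boxer \cite{Bo} and of Goldring and Koskivirta \cite{GK} exhibit this curve as the preimage of a line under a finite map to projective space. This puts us in the setting of the Lefschetz theory of Grothendieck \cite{SGA2}, Hironaka and Matsumura \cite{HM}, and Faltings \cite{Fa}. For the Satake boundary, a bound on the number of defining equations was used in a similar way by Bruinier and Raum \cite{BR}.

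To obtain a finitely presented representation we need more: a single infinitesimal thickening of the curve must suffice for all levels at once. We prove this in Proposition~\ref{prop:uniform} by means of the trace of Frobenius, in the manner of Fujita's vanishing theorem \cite{Fu}.

Section~\ref{sect:2} collects the facts on Shimura varieties that we use. In Section~\ref{sect:3} we prove that formal modular forms are classical. Section~\ref{sect:4} contains the uniformity statement, the construction of $\Pi_\rho$, and examples.

\section{Shimura varieties of PEL type}
\label{sect:2}

Here we fix notation and state the results from the literature on which the paper depends.

\subsection{Integral models}

Consider a PEL datum of type A or C which is unramified at the odd prime $p$, as in \cite{Ko}. Write $G$ for its group and $\mu$ for its cocharacter. We assume that the Shimura variety has dimension $d>0$, and we fix an embedding of the reflex field into $W[1/p]$.

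For a neat compact open subgroup $K\subset G(\A_f^p)$, let $\calX_K$ be the integral canonical model over $W$ with hyperspecial level at $p$, and let $X_K$ be its special fiber. It is smooth and quasi-projective. The transition maps for varying $K$ are finite \'etale, and $G(\A_f^p)$ acts on the tower. A representation $\rho$ of the Levi subgroup defined by $\mu$ gives an automorphic vector bundle $V_\rho$, which is equivariant for this action.

By \cite[Chapter 7]{La}, the scheme $\calX_K$ is open and fiberwise dense in its minimal compactification $\calX_K^*$, which is flat and projective over $W$. The Hodge line bundle $\omega$ extends to an ample line bundle on $\calX_K^*$. The boundary has the same dimension in both fibers. We write $X_K^*$ for the special fiber of $\calX^*_K$.

\subsection{The basic locus}
\label{sect:2.2}

Let $S_K\subset X_K$ be the basic Newton stratum, and let $\hat\calX_K$ be the completion of $\calX_K$ along $S_K$. In the Siegel case $S_K$ is the supersingular locus. Let $I$ be the group of self-quasi-isogenies of a basic point, and put $J=I(\Q_p)$. Then $I$ is an inner form of $G$, and $I(\A_f^p)\cong G(\A_f^p)$. We define $\calA(K)$ by \eqref{eq:alg}.

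Let $\mathbb X$ be the $p$-divisible group of the basic point, and let $\calM$ be the associated Rapoport--Zink space over $W$. By \cite[Theorem 6.30]{RZ} (see also \cite[Section 3.3]{HP}), there is a Hecke equivariant isomorphism
\begin{align}
\label{eq:unif}
\hat\calX_K\cong I(\Q)\bs\big(\calM\times G(\A_f^p)/K\big).
\end{align}
The pull back of $V_\rho$ is a $J$-equivariant bundle on $\calM$. It is built from the universal $p$-divisible group and does not depend on $K$. We denote it by $V_\rho$ as well. We use the following facts.

\begin{itemize}
\item[(a)] The scheme $\calM_\red$ is locally of finite type, and its irreducible components are projective \cite[Chapters 2 and 3]{RZ}. In particular, $S_K$ is projective.
\item[(b)] The group $J$ acts transitively on the connected components of $\calM_\red$, see \cite[Theorem 1.2]{CKV}.
\item[(c)] The group $I(\Q)$ is dense in $J$. This is weak approximation \cite[Section 7.3]{PR}. It applies because the derived group of $I$ is simply connected and the quotient torus is unramified at $p$.
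\item[(d)] If $Y_0\subset\calM_k$ is a quasi-compact closed subscheme, then an open subgroup of $J$ acts trivially on $Y_0$ and on $V_\rho|_{Y_0}$. The set of $j\in J$ with $jY_0\cap Y_0\neq\emptyset$ is relatively compact.
\end{itemize}

To see (d), let $\varrho$ be the universal quasi-isogeny over $Y_0$, and choose $n$ such that $p^n\varrho$ and $p^n\varrho^{-1}$ are isogenies. An element of $J\cap(1+p^{2n+1}\End(\mathbb X))$ induces an automorphism of the universal group over $Y_0$ which is congruent to $1$ modulo $p$. If $jY_0$ meets $Y_0$, then $j$ and $j^{-1}$ lie in $p^{-2n}\End(\mathbb X)$.

Write $G^\ad_{\Q_p}=\prod_iG_i$ as a product of $\Q_p$-simple groups. Correspondingly, we have $\mu^\ad=(\mu_i)$ and $I^\ad_{\Q_p}=\prod_iJ_i$.

\begin{definition}
\label{def:H}
We say that \emph{hypothesis \textup{(H)}} holds if $J_i$ is isotropic over $\Q_p$ for every $i$ such that $\mu_i$ is non-trivial.
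\end{definition}

\begin{lemma}
\label{lem:codim}
If \textup{(H)} holds, then $d\geq2$, and the boundary of $\calX_K^*$ has codimension at least $2$ in both fibers.
\end{lemma}

\begin{proof}
Otherwise $G^\ad$ has a $\Q$-simple factor whose symmetric domain is the upper half plane. Then some $G_i$ is of the form $\Res_{F/\Q_p}\PGL_2$, with $\mu_i$ non-trivial at exactly one embedding of $F$. The group $J_i$ comes from the quaternion division algebra over $F$, and so it is anisotropic.
\end{proof}

\subsection{Ekedahl--Oort strata}

Let $X_K=\coprod_wX_{K,w}$ be the Ekedahl--Oort stratification. It is indexed by certain elements $w$ of the Weyl group, and $X_{K,w}$ has dimension $\ell(w)$, see \cite{VW}. The next theorem is due to Boxer \cite[Chapters 4 and 6]{Bo}; see also \cite{GK}.

\begin{theorem}
\label{thm:hasse}
There is a stratification $X_K^*=\coprod_wX^*_{K,w}$ into reduced locally closed subschemes with the following properties:
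\begin{itemize}
\item[(i)] We have $X^*_{K,w}\cap X_K=X_{K,w}$, and this set is dense in $X^*_{K,w}$.
\item[(ii)] The closure of $X^*_{K,w}$ is the union of $X^*_{K,w}$ and strata of smaller dimension.
\item[(iii)] On this closure there is a section $h_w$ of a positive power of $\omega$ whose non-vanishing locus is $X^*_{K,w}$. The $h_w$ are compatible with change of level and invariant under $G(\A_f^p)$.
\end{itemize}
\end{theorem}

In the Siegel case the following lemma is contained in \cite{Oo}. The argument we give is standard in the theory of affine Deligne--Lusztig varieties, compare \cite{GH}.

\begin{lemma}
\label{lem:basic}
If \textup{(H)} holds, then every Ekedahl--Oort stratum of dimension at most $1$ is contained in $S_K$.
\end{lemma}

\begin{proof}
Let $\sigma$ be the Frobenius of $W$, and let $\mathcal I\subset G(W)$ be the standard Iwahori subgroup. Let $\tau$ represent the element of length $0$ of the extended affine Weyl group which belongs to the double coset of $\mu(p)$. Its $\sigma$-conjugacy class is the basic one. By \cite[Theorem 1.1]{Vi} and \cite{VW}, the Frobenius of the Dieudonn\'e module at a point of $X_{K,w}$ is $\sigma$-conjugate to an element of $\mathcal Iw\tau\mathcal I$. If $\ell(w)\leq1$, then either $w=1$, or $w$ is a simple reflection in a factor $G_i$ with $\mu_i$ non-trivial.

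Put $\sigma'=\operatorname{Ad}(\tau)\circ\sigma$. Let $\Sigma$ be empty if $w=1$, and otherwise let it be the $\sigma'$-orbit of $w$ in the affine Dynkin diagram of $G_i$ over $W[1/p]$. The rank of $J_i$ is one less than the number of $\sigma'$-orbits in this diagram \cite[Section 1]{Ti}. By (H), the set $\Sigma$ is therefore not the whole diagram. Since $\sigma'$ permutes the connected components transitively, $\Sigma$ contains none of them. Hence $\Sigma$ defines a $\sigma'$-stable parahoric subgroup $\mathcal P\supset\mathcal I$, and $\mathcal Iw\tau\mathcal I\subset\mathcal P\tau$. By Lang's theorem for $(\mathcal P,\sigma')$, every element of $\mathcal P\tau$ is $\sigma$-conjugate to $\tau$.
\end{proof}

\section{Formal modular forms}
\label{sect:3}

From now on we assume (H). In this section the level $K$ is fixed, and we omit it from the notation.

\subsection{A finite map to projective space}
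\label{sect:3.1}

Let $Z_j\subset X^*$ be the union of the strata of dimension at most $j$, with its reduced structure. It is closed by Theorem~\ref{thm:hasse}. We put $L=Z_1$. Since $S$ is projective, Lemma~\ref{lem:basic} and Theorem~\ref{thm:hasse}(i) show that
\[
L\subset S\subset X.
\]
Let $x_0,\dots,x_d$ be the coordinates on $\PP^d$, and let $\Lambda\subset\PP^d_k$ be the line $x_2=\dots=x_d=0$.

\begin{proposition}
\label{prop:map}
There are an integer $m>0$ and sections $F_0,\dots,F_d\in H^0(\calX^*,\omega^{\otimes m})$ with the following properties:
\begin{itemize}
\item[(i)] For $2\leq j\leq d$, the zero set of $F_j$ on $Z_j$ is $Z_{j-1}$, and the restriction of $F_j$ to $Z_j\cap X$ is Hecke invariant.
\item[(ii)] The $F_j$ define a finite surjective morphism $f:\calX^*\to\PP^d_W$, and $f^{-1}(\Lambda)=L$ as sets.
\end{itemize}
\end{proposition}

\begin{proof}
Replacing the $h_w$ by powers, we may assume that they all have the same weight. Let $2\leq j\leq d$, and let $Z'_j$ be the disjoint union of $Z_{j-1}$ and the closures of the strata of dimension $j$. The map $Z_j'\to Z_j$ is finite and surjective, and it is an isomorphism over $Z_j\setminus Z_{j-1}$.

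The sections $h_w$, together with the zero section on $Z_{j-1}$, define a section on $Z'_j$ which vanishes exactly over $Z_{j-1}$. A high power of it lies in the conductor of $Z_j'\to Z_j$ and therefore descends to $Z_j$. Since $\omega$ is ample, a further power lifts to a section $F_j$ on $\calX^*$. This gives (i).

By (i), the common zero set of $F_2,\dots,F_d$ on $X^*$ is $L$. As $\dim L\leq1$, there are sections $F_0,F_1$ of a power of $\omega$ on $\calX^*$ with no common zero on $L$. After passing to powers, all $F_j$ have the same weight $m$. They have no common zero on the special fiber, and hence none on the proper scheme $\calX^*$. The resulting morphism $f$ is finite because $\omega$ is ample. It is surjective for dimension reasons.
\end{proof}

Let $P\subset\PP^d_W$ be the complement of the image of the boundary under $f$, and put
\[
\calX^\circ=f^{-1}(P)\subset\calX.
\]
Since $L$ does not meet the boundary, $P$ contains $\Lambda$. By Lemma~\ref{lem:codim}, the complements of $P$ in $\PP^d_W$ and of $\calX^\circ$ in $\calX$ have codimension at least $2$ in both fibers. The morphism $f:\calX^\circ\to P$ is finite and flat, since source and target are smooth over $W$ of the same dimension.

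\begin{lemma}
\label{lem:meets}
Every connected component of $S$ meets $L$.
\end{lemma}

\begin{proof}
The set $L$ is non-empty because $f$ is surjective. Under \eqref{eq:unif}, the Ekedahl--Oort type of a point depends only on its component in $\calM_\red$, and it is unchanged by the action of $J$. The assertion now follows from (b) in Section~\ref{sect:2.2}.
\end{proof}

\subsection{Vector bundles near a line}

For $R=W$ or $R=W/p^r$, let $\hat P_R$ be the completion of $P_R$ along $\Lambda$. We fix an embedding $W\to\C_p$ and write
\[
]\Lambda[\;=\{x\in\PP^{d,\mathrm{an}}_{\C_p}\mid\; |x_j|<\max(|x_0|,|x_1|)\text{ for }2\leq j\leq d\}
\]
for the tube of $\Lambda$. It is contained in $P_{\C_p}^{\mathrm{an}}$. The following argument goes back to \cite[Expos\'e XII]{SGA2}.

\begin{lemma}
\label{lem:line}
If $\calE$ is a vector bundle on $P_R$, then $H^0(P_R,\calE)\to H^0(\hat P_R,\calE)$ is an isomorphism. If $\calE$ is a vector bundle on $P_{\C_p}$, then $H^0(P_{\C_p},\calE)\to H^0(]\Lambda[,\calE)$ is an isomorphism.
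\end{lemma}

\begin{proof}
First let $\calE=\calO(a)$. Since the complement of $P$ has codimension at least $2$ in both fibers, the sections on $P_R$ or $P_{\C_p}$ are the homogeneous polynomials of degree $a$. Using the projection to $(x_0:x_1)$, a section on $\hat P_R$ or on $]\Lambda[$ has a unique expansion
\begin{align}
\label{eq:expansion}
\sum_{\alpha}g_\alpha\, x_2^{\alpha_2}\cdots x_d^{\alpha_d},\qquad g_\alpha\in H^0\big(\PP^1,\calO(a-|\alpha|)\big).
\end{align}
The coefficients are polynomials, and they vanish for $|\alpha|>a$. This proves the lemma for $\calO(a)$.

In general, choose a presentation of $\calE^\vee$ by sums of line bundles $\calO(-a)$. Its dual is an exact sequence
\[
0\to\calE\to\bigoplus_i\calO(a_i)\to\bigoplus_j\calO(b_j).
\]
A presentation remains one after any pull back, so this sequence remains exact on $\hat P_R$ and on $]\Lambda[$. The lemma follows from the left exactness of $H^0$.
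\end{proof}

For rational functions we use Theorems 3.3 and 2.7 of \cite{HM}, which together give the following.

\begin{theorem}
\label{thm:HM}
Let $h:Z\to\PP^d$ be a finite surjective morphism from an integral variety over an algebraically closed field, where $d\geq2$. Then every formal rational function on the completion of $Z$ along the preimage of a line is a rational function on $Z$.
\end{theorem}

\subsection{Algebraization}

\begin{theorem}
\label{thm:formal}
Assume \textup{(H)}, and let $R=W$ or $R=W/p^r$.
\begin{itemize}
\item[(i)] For every vector bundle $V$ on $\calX_R$, the map $H^0(\calX_R,V)\to H^0(\hat\calX_R,V)$ is an isomorphism.
\item[(ii)] Every formal rational function on $\hat\calX_k$ is a rational function on $X$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $\hat\calX_{R,L}$ be the completion of $\calX_R$ along $L$, and consider the restriction maps
\begin{align}
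\label{eq:two}
H^0(\calX_R,V)\to H^0(\hat\calX_R,V)\to H^0(\hat\calX_{R,L},V).
\end{align}
Since $\calX_R$ is smooth over $R$ and the complement of $\calX^\circ$ has codimension at least $2$ in the fibers, the first group equals $H^0(\calX_R^\circ,V)=H^0(P_R,f_*V)$. Since $f$ is finite and $f^{-1}(\Lambda)=L$, the third group equals $H^0(\hat P_R,f_*V)$. The sheaf $f_*V$ is a vector bundle on $P_R$. By Lemma~\ref{lem:line}, the composition in \eqref{eq:two} is bijective.

It remains to show that the second map in \eqref{eq:two} is injective. Let $R=k$. The formal scheme $\hat\calX_k$ is regular, so a section which vanishes in the completed local ring at one point vanishes on the connected component of that point. Injectivity therefore follows from Lemma~\ref{lem:meets}. For general $R$, filter $V$ by the subsheaves $p^iV$ and apply the case $R=k$ to the graded pieces. This proves (i).

The ring of formal rational functions on $\hat\calX_k$ is a product of fields, one for each connected component of $S$. By Lemma~\ref{lem:meets}, it injects into the corresponding ring for $\hat\calX_{k,L}$. Assertion (ii) follows from Theorem~\ref{thm:HM}, applied to the irreducible components of $X^*$.
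\end{proof}

Now let $K_p\subset G(\Z_p)$ be an open subgroup, and let $\Sh$ be the Shimura variety of level $K_pK$ over $\C_p$. It is finite \'etale over $\calX_{\C_p}$. Let $\calS\subset\Sh^{\mathrm{an}}$ be the preimage of the tube of $S$.

\begin{theorem}
\label{thm:rigid}
Assume \textup{(H)}.
\begin{itemize}
\item[(i)] For every vector bundle $V$ on $\Sh$, the map $H^0(\Sh,V)\to H^0(\calS,V)$ is an isomorphism.
\item[(ii)] Every meromorphic function on $\calS$ is the restriction of a rational function on $\Sh$.
\end{itemize}
\end{theorem}

\begin{proof}
Let $h:\Sh\to\PP^d_{\C_p}$ be the map induced by $f$. It is finite and flat over $P_{\C_p}$. The open subspace $\calS'=h^{-1}(]\Lambda[)$ of $\calS$ is the preimage of the tube of $L$.

Since $\calX$ is smooth, the tube of a connected component of $S$ is connected, compare \cite[Theorem 7.4.1]{dJ}. Every connected component of $\calS$ maps onto such a tube. By Lemma~\ref{lem:meets}, it therefore meets $\calS'$. The identity principle shows that $H^0(\calS,V)\to H^0(\calS',V)$ is injective. As in the preceding proof, Lemma~\ref{lem:line} shows that $H^0(\Sh,V)\to H^0(\calS',V)$ is bijective. This proves (i).

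For (ii), let $E\subset\calS'$ be the preimage under $h$ of the line $x_2=\dots=x_d=0$ in $\PP^d_{\C_p}$. This is a projective curve. Each connected component of $\calS'$ is finite and flat over the connected space $]\Lambda[$, and so it meets $E$. Hence every connected component of $\calS$ meets $E$.

As $\calS$ is smooth, a meromorphic function on it is a quotient $s/t$ of two sections of a line bundle, where $t$ does not vanish on any component. We restrict the line bundle and the sections to the infinitesimal neighborhoods of $E$. By rigid GAGA we obtain a formal rational function on the completion of $\Sh$ along $E$. By Theorem~\ref{thm:HM}, applied to the normalization of $\PP^d$ in each component of $\Sh$, it is a rational function. This function agrees with $s/t$ at the completed local rings of the points of $E$. By the identity principle, they agree on $\calS$.
\end{proof}

\section{Modular forms and representations of $J$}
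\label{sect:4}

In this section everything is over $k$. We fix a neat level $K_0$ and apply Section~\ref{sect:3.1} to it. We write $X$ for $X_{K_0}$, and $f:X^\circ\to P$ for the special fiber of the finite flat map constructed there. Twists on $X^\circ$ are taken with respect to $f^*\calO(1)=\omega^{\otimes m}$.

\subsection{A bound which is uniform in the level}
\label{sect:4.1}

If $N$ is a vector bundle on $X^\circ$ and $\pi:X'\to X^\circ$ is finite \'etale, we put
\[
N_\pi=f_*\pi_*\pi^*N.
\]
This is a vector bundle on $P$, and the functor $N\mapsto N_\pi$ is exact. Let $\omega_f=\Omega^d_{X^\circ}(d+1)$ be the relative dualizing sheaf of $f$. Since $\pi$ is \'etale, duality for finite flat morphisms gives
\begin{align}
\label{eq:dual}
(N_\pi)^\vee\cong(N^\vee\otimes\omega_f)_\pi.
\end{align}

\begin{lemma}
\label{lem:curve}
For every $N$ there is an integer $c$ such that $H^1(\Lambda,N_\pi(u))=0$ for all $u\geq c$ and all $\pi$.
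\end{lemma}

\begin{proof}
Let $C=f^{-1}(\Lambda)$, a projective scheme of dimension $1$. Call a coherent sheaf $\calG$ on $C$ \emph{bounded} if there is a $c$ such that $H^1(\pi^{-1}C,\pi^*\calG(u))=0$ for all $u\geq c$ and all $\pi$. We show that every $\calG$ is bounded.

Sheaves with finite support are bounded, and so are extensions and quotients of bounded sheaves. Let $\nu:\tilde C\to C$ be the normalization of a reduced irreducible component. The pull back of $\Omega^1_{\tilde C}$ to an \'etale cover of $\tilde C$ is the canonical bundle of that cover. By Serre duality, all twists of $\nu_*\Omega^1_{\tilde C}$ are therefore bounded. Every coherent sheaf on $\nu(\tilde C)$ receives a map from a finite sum of such twists whose cokernel has finite support, and so it is bounded. Finally, every coherent sheaf on $C$ is a successive extension of sheaves on the reduced irreducible components.
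\end{proof}

\begin{lemma}
\label{lem:lift}
For every $N$ there is an integer $a_0$ such that
\[
H^0(P,N_\pi(a))\to H^0(\Lambda,N_\pi(a))
\]
is surjective for all $a\geq a_0$ and all $\pi$.
\end{lemma}

\begin{proof}
1. We begin with $N=\Omega^d_{X^\circ}$, and write $\calF=N_\pi$. Let $\varphi$ denote the absolute Frobenius. Since $X^\circ$ is smooth, the trace of Frobenius gives an exact sequence of vector bundles
\[
0\to B\to\varphi_*\Omega^d_{X^\circ}\to\Omega^d_{X^\circ}\to0.
\]
Its formation commutes with \'etale pull back. Hence we obtain an exact sequence of vector bundles on $P$,
\begin{align}
\label{eq:trace}
0\to B_\pi\to\varphi_*\calF\to\calF\to0.
\end{align}
Let $c$ be the constant of Lemma~\ref{lem:curve} for $B$, and let $a\geq\max(c,d)$.

For a power $q\geq 1$ of $p$, let $\Lambda^{[q]}$ be the subscheme defined by $x_2^q,\dots,x_d^q$. Its structure sheaf is a successive extension of sheaves $\calO_\Lambda(-t)$ with $0\leq t\leq(d-1)(q-1)$. For such $t$ we have $qa-t\geq a\geq c$. Hence $H^1(\Lambda^{[q]},B_\pi(qa))=0$. We twist \eqref{eq:trace} by $\calO(qa)$ and restrict it to $\Lambda^{[q]}$. Since $\varphi^{-1}(\Lambda^{[q]})=\Lambda^{[pq]}$, we find that the trace
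\[
H^0(\Lambda^{[pq]},\calF(pqa))\to H^0(\Lambda^{[q]},\calF(qa))
\]
is surjective. By iteration, the right vertical map in the commutative diagram
\[
\begin{array}{ccc}
H^0(P,\calF(qa))&\longrightarrow&H^0(\Lambda^{[q]},\calF(qa))\\
\downarrow&&\downarrow\\
H^0(P,\calF(a))&\longrightarrow&H^0(\Lambda,\calF(a))
\end{array}
\]
is surjective for every $q$.

It now suffices to find one $q$, which may depend on $\pi$, for which the upper map is surjective. Extend $\calF$ to a coherent sheaf $\bar\calF$ on $\PP^d$. Since $\bar\calF$ is locally free near $\Lambda$, the Koszul complex of $x_2^q,\dots,x_d^q$ with coefficients in $\bar\calF(qa)$ is a resolution of $\calF(qa)|_{\Lambda^{[q]}}$. Its $i$-th term is a sum of copies of $\bar\calF(q(a-i))$, where $0\leq i\leq d-1<a$. For large $q$ these sheaves have no higher cohomology, by Serre's vanishing theorem. Then every section on $\Lambda^{[q]}$ lifts to $\PP^d$, as required.

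2. For general $N$, choose an exact sequence of vector bundles
\[
0\to N'\to\Omega^d_{X^\circ}(-b)^{\oplus r}\to N\to0
\]
on $X^\circ$. Let $a$ be large, independently of $\pi$. By Lemma~\ref{lem:curve} for $N'$, a section of $N_\pi(a)$ on $\Lambda$ lifts to a section of $\calF(a-b)^{\oplus r}$ on $\Lambda$. By the first step, the latter extends to $P$.
\end{proof}

For a tuple $\mathbf q=(q_2,\dots,q_d)$ of positive integers, let $\Lambda_{\mathbf q}\subset P$ be the subscheme defined by $x_2^{q_2},\dots,x_d^{q_d}$.

\begin{proposition}
\label{prop:uniform}
Let $V$ be a vector bundle on $X^\circ$. There is an integer $n$ such that
\[
H^0(P,V_\pi)\to H^0(\Lambda_{\mathbf q},V_\pi)
\]
is an isomorphism for all $\pi$ and all $\mathbf q$ with $q_2,\dots,q_d\geq n$.
\end{proposition}

\begin{proof}
Put $\calE=V_\pi$. By \eqref{eq:dual} and Lemmas~\ref{lem:curve} and~\ref{lem:lift}, there is an $a\geq0$, independent of $\pi$, such that $\calE^\vee(a)|_\Lambda$ is globally generated and all its sections extend to $P$. We claim that $n=a+2$ has the required property.

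Extending a basis of $H^0(\Lambda,\calE^\vee(a))$, we get a map $\calO_P^{\oplus r}\to\calE^\vee(a)$, which is surjective near $\Lambda$. On $\Lambda\cong\PP^1$ it is the evaluation map of a globally generated bundle, so its kernel there is a sum of copies of $\calO_\Lambda(-1)$. Dualizing, we obtain an exact sequence of vector bundles
\[
0\to\calE\xrightarrow{\ \iota\ }\calO(a)^{\oplus r}\to\calQ\to0
\]
on a neighborhood of $\Lambda$, where $\calQ|_\Lambda$ is a sum of copies of $\calO_\Lambda(a+1)$.

Filter the ideal of $\Lambda_{\mathbf q}$ by the order of vanishing along $\Lambda$. The graded pieces are sums of sheaves $\calO_\Lambda(-t)$ with $t\geq a+2$. Consequently, a section of $\calO(a)$ or of $\calQ$ on $\hat P_k$ which vanishes on $\Lambda_{\mathbf q}$ is zero. By means of $\iota$ and Lemma~\ref{lem:line}, this proves injectivity.

Let $s\in H^0(\Lambda_{\mathbf q},\calE)$. The expansion \eqref{eq:expansion} shows that $\iota(s)$ is the restriction of a vector $u$ of homogeneous polynomials of degree $a$. The image of $u$ in $\calQ$ vanishes on $\Lambda_{\mathbf q}$, and hence on $\hat P_k$. Thus $u=\iota(\hat s)$ for a section $\hat s$ of $\calE$ on $\hat P_k$. Since $\iota$ is locally split, $\hat s$ restricts to $s$. By Lemma~\ref{lem:line}, it extends to $P$.
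\end{proof}

\subsection{A Hecke stable thickening}

For an open subgroup $K\subset K_0$, let $Y_K\subset X_K$ be the scheme theoretic preimage of $\Lambda_{\mathbf q}$. It is a projective curve supported in $S_K$. The following construction is the one used to produce Hecke equivariant regular sequences in \cite{Bo} and \cite{GK}.

\begin{lemma}
\label{lem:stable}
For every $n$ there is a tuple $\mathbf q$ with $q_2,\dots,q_d\geq n$ such that the system of subschemes $(Y_K)_K$ is stable under $G(\A_f^p)$.
\end{lemma}

\begin{proof}
We construct closed subschemes $Y^{(j)}\subset X$ with support $Z_j\cap X$, whose preimages in the tower are stable under $G(\A_f^p)$. Put $Y^{(d)}=X$, and suppose that $Y^{(j)}$ is given, where $j\geq2$. Choose a power $q_j\geq n$ of $p$ such that the $q_j$-th power of the nilradical of $Y^{(j)}$ is zero. The same then holds on all \'etale covers of $Y^{(j)}$.

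Let $\gamma\in G(\A_f^p)$. By Proposition~\ref{prop:map}(i), the section $\gamma^*F_j-F_j$ vanishes on the preimage of $Y^{(j)}_\red$. Hence $\gamma^*F_j^{q_j}=F_j^{q_j}$ on the preimage of $Y^{(j)}$. We let $Y^{(j-1)}$ be the zero scheme of $F_j^{q_j}$ in $Y^{(j)}$. At the end of the induction we have $Y^{(1)}=Y_{K_0}$.
\end{proof}

Fix a weight $\rho$. Take $n$ as in Proposition~\ref{prop:uniform} for $V=V_\rho$, and take $\mathbf q$ as in Lemma~\ref{lem:stable}. The preimage of $X^\circ$ in $X_K$ has a complement of codimension at least $2$. Therefore restriction gives Hecke equivariant isomorphisms
\begin{align}
\label{eq:finite}
M_\rho(K)=H^0(X_K,V_\rho)\cong H^0(Y_K,V_\rho)\qquad\text{for all open }K\subset K_0.
\end{align}

Since the system $(Y_K)_K$ is stable under $G(\A_f^p)$, it corresponds under \eqref{eq:unif} to an $I(\Q)$-stable closed subscheme $\calY\subset\calM_k$, locally of finite type over $k$, with
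\begin{align}
\label{eq:Y}
Y_K\cong I(\Q)\bs\big(\calY\times G(\A_f^p)/K\big).
\end{align}

\begin{lemma}
The subscheme $\calY$ is stable under $J$.
\end{lemma}

\begin{proof}
By (a) in Section~\ref{sect:2.2}, the schematic closure of a quasi-compact open subset of $\calY$ is proper over $k$. It therefore suffices to show that $jY_0\subset\calY$ for every $j\in J$ and every quasi-compact closed subscheme $Y_0\subset\calY$. By (d), an open subgroup $H\subset J$ acts trivially on $Y_0$. By (c), there is a $\gamma\in I(\Q)\cap jH$. Then $jY_0=\gamma Y_0\subset\calY$.
\end{proof}

\subsection{The representation $\Pi_\rho$}
\label{sect:4.3}

Recall that a smooth representation of $J$ is called \emph{finitely presented} if it is the cokernel of a map between finite sums of representations $\cind_H^Jk$, with $H\subset J$ compact open.

\begin{proposition}
\label{prop:Pi}
There is a finitely presented smooth representation $\Pi_\rho$ of $J$ whose full linear dual is $J$-equivariantly isomorphic to $H^0(\calY,V_\rho)$.
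\end{proposition}

\begin{proof}
Since $Y_{K_0}$ is quasi-compact, there is a quasi-compact open subset $U\subset\calY$ whose $J$-translates cover $\calY$. Let $Y_0$ be its schematic closure, which is proper over $k$. Let $H\subset J$ be a compact open subgroup which acts trivially on $Y_0$ and on $V_\rho|_{Y_0}$.

The sequence
\begin{align}
\label{eq:cech}
0\to H^0(\calY,V_\rho)\to\prod_{j\in J/H}H^0(jY_0,V_\rho)\to\prod_{j,j'\in J/H}H^0(jY_0\cap j'Y_0,V_\rho)
\end{align}
is exact, where the intersections are scheme theoretic. Indeed, a compatible family $(s_j)$ glues over the open sets $jU$ to a section $s$ on $\calY$. On $jY_0\cap j'U$ we have $s=s_{j'}=s_j$, and these open subschemes cover $jY_0$.

By (d), there are only finitely many double cosets $HjH$ with $Y_0\cap jY_0\neq\emptyset$. Let $j_1,\dots,j_t$ represent them, and put $H_i=H\cap j_iHj_i^{-1}$. The last map in \eqref{eq:cech} is the transpose of a map
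\[
\bigoplus_{i=1}^t\cind_{H_i}^J\,H^0(Y_0\cap j_iY_0,V_\rho)^\vee\to\cind_H^J\,H^0(Y_0,V_\rho)^\vee.
\]
The inducing representations are finite dimensional and trivial. We let $\Pi_\rho$ be the cokernel of this map.
\end{proof}

\begin{theorem}
\label{thm:JL}
Assume \textup{(H)}. For every neat compact open subgroup $K\subset G(\A_f^p)$, there is a Hecke equivariant isomorphism
\[
M_\rho(K)\cong\Hom_J(\Pi_\rho,\calA(K)).
\]
\end{theorem}

\begin{proof}
First let $K\subset K_0$. By \eqref{eq:finite} and \eqref{eq:Y}, the space $M_\rho(K)$ consists of the functions
\[
\Phi:G(\A_f^p)/K\to H^0(\calY,V_\rho)=\Hom_k(\Pi_\rho,k)
\]
with $\Phi(\gamma x)=\gamma\Phi(x)$ for all $\gamma\in I(\Q)$. Given $\Phi$ and $v\in\Pi_\rho$, define a function on $I(\A_f)=J\times G(\A_f^p)$ by
\[
\Phi_v(j,x)=\Phi(x)(jv).
\]
It is left invariant under $I(\Q)$ and right invariant under $K$. It is locally constant because $\Pi_\rho$ is smooth. The map $v\mapsto\Phi_v$ is a $J$-homomorphism from $\Pi_\rho$ to $\calA(K)$. Conversely, such a homomorphism $\psi$ gives the function $\Phi(x)(v)=\psi(v)(1,x)$. These constructions are inverse to each other. They commute with change of level and with the action of $G(\A_f^p)$.

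For general $K$, choose an open normal subgroup $K'\subset K$ contained in $K_0$, and take $K/K'$-invariants in the isomorphism for $K'$. By \'etale descent, the left hand side becomes $M_\rho(K)$.
\end{proof}

Corollary~\ref{cor:intro} follows by passing to the subspaces annihilated by $\mathfrak m$.

\begin{remark}
The representation $\Pi_\rho$ depends on the choice of the thickening. We do not claim that it is admissible.
\end{remark}

\subsection{Examples}

An anisotropic adjoint $\Q_p$-simple group comes from a division algebra. Hence (H) can fail only at a factor of the form $G_i=\Res_{F/\Q_p}\PGL_n$. It fails there exactly when the sum of the degrees of $\mu_i$ over the embeddings of $F$ is prime to $n$. This gives the following cases.

\smallskip

1. For $G=\GSp_{2g}$ with $g\geq2$, hypothesis (H) holds at every $p$. Thus Theorems~\ref{thm:intro1}, \ref{thm:intro2}, and~\ref{thm:intro3} are special cases of Theorems~\ref{thm:JL}, \ref{thm:formal}, and~\ref{thm:rigid}.

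\smallskip

2. Let $G$ be a unitary similitude group of signature $(a,b)$, with $ab>0$, over an imaginary quadratic field. If $p$ is inert, then (H) holds for $a+b\geq3$. If $p$ is split, then it holds for $\gcd(a,b)>1$. For signature $(1,b)$ at a split prime the basic locus is finite, and Theorem~\ref{thm:formal} fails. Our results do not decide the other coprime signatures, such as $(2,3)$.

\smallskip

3. For the Hilbert modular variety of a totally real field $F$, hypothesis (H) holds if all primes of $F$ above $p$ have even degree. If $F$ is real quadratic and $p$ is inert, then $I$ comes from the quaternion algebra over $F$ which is ramified only at the two real places, and
\[
J=\{j\in\GL_2(\Q_{p^2})\mid\;\det j\in\Q_p^\times\}.
\]
Thus the weights in which a system of eigenvalues $\mathfrak m$ occurs on the Hilbert modular surface modulo $p$, partial weight one included, are determined by the smooth representation $\calA(K)[\mathfrak m]$ of this group. For conjectures on such weights in terms of Galois representations we refer to \cite{DS}.

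\end{document}
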